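\documentclass[12pt]{amsart}
\usepackage{amssymb,a4wide}
\newcommand{\D}{\mathbb D}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}

\title[Interpolation and sampling with arbitrary radial weights]
{Interpolation and sampling in Bergman spaces with arbitrary radial weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Two densities are attached to an arbitrary radial measure $\mu$ on the unit disk, and it is determined exactly when Seip's density theorem holds in the Bergman space $A^p_\mu$. For $0<p\le1$ it always holds. For $1<p<\infty$ it holds if and only if $\mu$ has an engulfing property, which is shared by the small, standard, and large weights studied earlier. In the remaining cases it fails only at the critical density. No radial Bergman space has a Riesz basis of normalized reproducing kernels.
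\end{abstract}
\maketitle

\section{Introduction}

Interpolating and sampling sequences for Bergman spaces with radial weights on the unit disk $\D$ are understood in three regimes. Seip \cite{S93} described them by densities for the standard weights. Borichev, Dhuez, and Kellay \cite{BDK} treated rapidly decreasing weights under several regularity conditions. Seip \cite{S13} then settled the small spaces, whose weights satisfy $w(1-t)\ge cw(1-2t)$; he dealt with $p=2$ and separated sequences, and noted that other exponents can be handled likewise. Recent work, such as \cite{HWZ} on the ball, also concerns regular weights. Each regime has its own density and its own proof, and weights that are irregular or move between the regimes are not covered. We will drop all assumptions on the weight and find out how far the density theorem remains true.

We fix $0<p<\infty$ and a finite positive Borel measure $\mu$ on $[0,1)$ with $\mu([r,1))>0$ for every $r<1$. The space $A^p_\mu$ consists of the analytic functions in $\D$ for which
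\[
\|f\|^p=\int_{[0,1)} M_p(r,f)^p\,d\mu(r)<\infty,\qquad
M_p(r,f)^p=\int_0^{2\pi}|f(re^{i\theta})|^p\frac{d\theta}{2\pi}.
\]
Everything will be expressed through the normalized monomials $e_n(z)=z^n/\|z^n\|$. Set
\[
\ph(z)=\max_{n\ge0}\log|e_n(z)|,\qquad
B_n(R)=\{z\in\D:\ \ph(z)-\log|e_n(z)|<R\}.
\]
The sequence $\|z^n\|$ is logarithmically convex, it tends to $0$, and $\|z^n\|^{1/n}\to1$. Hence $\ph$ is a convex, piecewise linear function of $\log|z|$ with integer slopes, it is constant near the origin and unbounded, and every $n$ realizes the maximum somewhere. The sets $B_n(R)$ are relatively compact annuli (a disk when $n=0$), and only finitely many of them meet a given compact set. We say that $\mu$ is \emph{engulfing} if for every $R$ there is an $R'$ such that the union of any two intersecting sets $B_n(R)$ and $B_{n'}(R)$ lies in some $B_{n''}(R')$. The term is borrowed from the theory of sections of convex functions \cite{CG}.

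Theorem~\ref{main} describes the interpolating and sampling sequences by strict density inequalities when $p\le1$ and $\mu$ is arbitrary, and when $p>1$ and $\mu$ is engulfing. Theorem~\ref{sharp} shows that this description is false in every other case. There the strict inequalities are still sufficient and the weak ones necessary, but we do not describe the sequences of critical density. The space then contains pieces resembling Paley--Wiener spaces, where that problem is of a different nature \cite{OS2}. It was remarked in \cite{BDHK} that no Bergman weight was known to admit a Riesz basis of reproducing kernels. We prove that no radial weight does.

Several ideas are borrowed. Our decomposition of the disk extends that of \cite{S13} and is akin to Lusky's \cite{L}, the scale function $\rho$ is of the kind used in \cite{LY}, and the first step in Lemma~\ref{norm} goes back to \cite{EK}. Densities built from Green functions appear in \cite{OS1}. Deriving strict inequalities from stability is Beurling's strategy (see \cite{S04}). The sufficiency proofs adapt methods of Berndtsson \cite{B} and of Berndtsson and Ortega-Cerd\`a \cite{BO}.

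\section{Carleson measures for $A^p_\mu$}

We write $z=e^{t+i\theta}$ and identify radial functions and annuli with functions and intervals of $t<0$. The Laplacian is normalized by $\Delta\log|z|=\delta_0$, and $\nu=\Delta\ph=d\ph'(t)\,d\theta/2\pi$. The symbols $\lesssim$ and $\simeq$ denote inequalities up to constants that depend only on the fixed data. Trivial estimates on a fixed compact part of $\D$ are omitted.

For $J=[a,b]$, let the \emph{deviation} $\kappa(J)$ be the maximal height of the chord of $\ph$ over $J$ above the graph. Then
\begin{equation}\label{tent}
\kappa(J)\le\ph(a)+\ph(b)-2\ph\Big(\frac{a+b}2\Big)=\int_J\dist(t,\partial J)\,d\ph'(t)\le2\kappa(J).
\end{equation}
We have $\kappa(B_n(R))=R$ for $n\ge1$. Conversely, an interval $J\subset[-1,0)$ with $\kappa(J)\le R$ lies in some $B_n(R+1)$, as is seen by rounding the slope of the chord.

Define $\rho(t)$ for $t\ge-1$ by
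\[
\ph(t+\rho(t))+\ph(t-\rho(t))-2\ph(t)=1,
\]
and set $\rho(t)=\rho(-1)$ for $t<-1$. Then $\rho(t)<|t|$, and \eqref{tent} gives $|\rho(t)-\rho(s)|\le|t-s|$. By convexity, for $t\ge-1$ and $R\ge1/2$,
\begin{equation}\label{dist}
\begin{aligned}
\dist(t,\partial J)&\le2R\rho(t)&&\text{if $t\in J$ and $\kappa(J)\le R$},\\
\dist(t,\partial B_n(2R+1))&\ge\rho(t)&&\text{if $t\in B_n(R)$}.
\end{aligned}
\end{equation}
Call $x$ an \emph{$R$-slope at $t$} if $\ph(s)\ge\ph(t)+x(s-t)-R$ for all $s$. The $R$-slopes form an interval of nonnegative numbers. The slopes $x_-$ and $x_+=x_-+1/\rho(t)$ of the chords over $[t-\rho(t),t]$ and $[t,t+\rho(t)]$ are $1$-slopes at $t$.

Let $t_1=-1$, and choose $t_k\uparrow0$ so that the \emph{cells} $J_k=[t_k,t_{k+1}]$ have deviation $1$. Let $J_0=(-\infty,-1]$, let $\Omega_k$ be the subset of $\D$ corresponding to $J_k$, and let $k(z)=k(t)$ be the index of a cell containing $t$. If $\ell$ is affine, then $\ph-\ell$ is monotone on all cells but at most one, and it varies by at least $1$ on each $J_k$, $k\ge1$, where it is monotone. Hence, for an $R$-slope $x$ at $t$,
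\begin{equation}\label{decay}
\ph(s)-\ph(t)-x(s-t)\ge|k(s)-k(t)|-2R-4.
\end{equation}
In particular, an interval of bounded deviation meets boundedly many cells.

Let $D(z)$ be the disk with center $z$ and radius $\rho(z)/100$, and let $cD(z)$ be its concentric dilates. On $2D(z)$ we have $\rho\simeq\rho(z)$, and $e^\ph$ is comparable to the modulus of a zero-free monomial. Put
\[
m_f(t)=M_p(e^t,f)^pe^{-p\ph(t)},\qquad f^*(z)=\sup_{D(z)}|f|e^{-\ph}.
\]
For analytic $f$ and $t\ge-1$, the sub-mean value property and Cauchy's estimate give
\begin{gather}
\rho(z)f^*(z)^p+\int_0^{2\pi}f^*(ze^{i\theta})^p\,d\theta\lesssim\max_{|s-t|\le\rho(t)/16}m_f(s),\label{local}\\
|f(w)|e^{-\ph(w)}\lesssim|f(z)|e^{-\ph(z)}+\delta f^*(z),\qquad w\in\delta D(z),\quad\delta\le1/2.\label{cauchy}
\end{gather}

\begin{lemma}\label{norm}
We have $\|f\|^p\simeq\sum_{k\ge1}m_f(t_k)\simeq\sum_k\max_{J_k}m_f\simeq\int_\D|f|^pe^{-p\ph}\rho\,d\nu$.
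\end{lemma}

\begin{proof}
We first show that two measures with comparable moments $\int r^{pn}d\mu$ give comparable norms. We may assume that $f$ is analytic across the unit circle. Divide $[-1,0]$ into intervals on which the convex nondecreasing function $v(t)=\log M_p(e^t,f)$ has deviation $1$ (at most $1$ on the last one). Let $\ell_j$ be the supporting line of $v$ parallel to the $j$th chord. Then $v-\ell_j\le1$ on the $j$th interval and, as above, $v-\ell_j\ge|i-j|-2$ on the $i$th. Thus $e^{pv}\simeq\sum_je^{p\ell_j}$ on $[-1,0]$, where each term is comparable to a multiple of some $r^{pn}$. Since $M_p$ increases, the range $r<1/e$ can be ignored, and the claim follows.

It therefore suffices to compare $\|f\|^p$ with the second and fourth expressions for $f=e_n$. Each $J_k$, $k\ge1$, lies in some $B_{n'}(2)$, so \eqref{tent} and \eqref{dist} give
\begin{equation}\label{mass}
\int_{\Omega_k}\rho\,d\nu\lesssim1 .
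\end{equation}
The upper bounds now follow from \eqref{decay}. For the lower bounds, note that $\overline{B_n(1)}$ contains some $t_k$ and that $\int_{B_n(1/2)}\rho\,d\nu\ge1/2$ by \eqref{tent} and \eqref{dist}, when $n$ is large. Finally, $\max_{J_k}m_f\lesssim m_f(t_k)+m_f(t_{k+1})$ by the convexity of $v$.
\end{proof}

Fix an integer $N\ge2/\min(p,1)$ and a number $0<\eps\le1$. We take $\eps=1$ in the next lemma and in $\Pi_w$ except in Section 5.

\begin{lemma}\label{peak}
Let $|w|\ge1/e$, and let $[x,x+1/T]$ consist of $1$-slopes at $\log|w|$. There is a polynomial $P$ with $P(w)=1$ and
\[
|P(z)|\lesssim e^{\eps(\ph(z)-\ph(w))}e^{-\eps|k(z)-k(w)|}(1+|z-w|/T)^{-N},\qquad z\in\D,
\]
such that $|P(z)|\simeq|z/w|^{\eps x}$ when $|z-w|<T$ and $|z|\ge1/e$.
\end{lemma}

\begin{proof}
With $\zeta=z/w$ and $M=\lceil\eps/(10NT)\rceil$, take
\[
P=\zeta^{\lceil\eps x\rceil}\big((1+\zeta+\dots+\zeta^{M-1})/M\big)^N.
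\]
Since $|\zeta|\le e$, we have $|P|\lesssim\max(|\zeta|^{\eps x},|\zeta|^{\eps(x+1/T)})(1+M|1-\zeta|)^{-N}$, and \eqref{decay} applies. If $|z-w|<T$, then $|\zeta^j-1|\le1/2$ for $j<M$.
\end{proof}

We write $P_w$ for the polynomial obtained from $[x_-,x_+]$, and $P_w=1$ if $|w|<1/e$. Thus
\[
|P_w|\lesssim e^{\eps(\ph-\ph(w))}\Pi_w,\qquad
\Pi_w(z)=e^{-\eps|k(z)-k(w)|}(1+|z-w|/\rho(w))^{-N}.
\]
The size of $\Pi_w(z)$ does not change when $z$ and $w$ move within $D(z)$ and $D(w)$.

We will also use the classical estimates for the Green function and harmonic measure of an annulus $A\subset\{1/e\le|z|<1\}$ centered at $0$. With $d=\dist(\cdot,\partial A)$ and absolute constants, they read
\begin{equation}\label{green}
g_A(z,w)\le\frac12\log\Big(1+\frac{Cd(z)d(w)}{|z-w|^2}\Big),\qquad
d\omega_z(w)\lesssim\frac{d(z)}{|z-w|^2}|dw|.
\end{equation}

\begin{theorem}\label{carleson}
A positive measure $\tau$ on $\D$ satisfies $\int|f|^pe^{-p\ph}d\tau\lesssim\|f\|^p$ if and only if
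\begin{equation}\label{C}
\tau(\{w\in\Omega_k:|w-z|<T\})\lesssim T\qquad\text{for all $k$, $z$, and $T\ge\rho(z)$}.
\end{equation}
In that case we also have $\int(f^*)^pd\tau\lesssim\|f\|^p$.
\end{theorem}

\begin{proof}
For the necessity we may assume that $k\ge1$ and $z\in\Omega_k$. The slope of the chord over $J_k$ is a $1$-slope at $z$, so it belongs to an interval of $1$-slopes of length $1/T$. The corresponding polynomial of Lemma~\ref{peak}, with $P(z)=1$, satisfies $|P|\simeq e^{\ph-\ph(z)}$ on the set in \eqref{C}, and $\|P\|^p\lesssim Te^{-p\ph(z)}$ by Lemma~\ref{norm}. This gives \eqref{C}.

Now assume \eqref{C}. By \eqref{dist}, the points of $\Omega_k$ with $\rho\le T$ lie within $O(T)$ of $\partial\Omega_k$. Hence the image of $\tau|_{\Omega_k}$ under $z\mapsto(1-\rho(z))z/|z|$ is a classical Carleson measure, uniformly in $k\ge1$. Carleson's theorem \cite{C} for Poisson integrals gives, for $1<q<\infty$ and $h\ge0$,
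\begin{equation}\label{poisson}
\int_{\Omega_k}\Big(\int\frac{\rho(z)h(\theta)\,d\theta}{(\rho(z)+|e^{i\theta}-z/|z||)^2}\Big)^qd\tau(z)\lesssim\int h^q\,d\theta .
\end{equation}
Let $\Omega_k\subset B_n(2)$ and $A=B_n(5)$, so that $d\simeq\rho$ on $\Omega_k$. Majorize $|f/e_n|^{p/2}$ by its Poisson integral in $A$, and use Harnack's inequality, \eqref{green}, and \eqref{poisson} with $q=2$. We get $\int_{\Omega_k}(f^*)^pd\tau\lesssim\max_{\overline A}m_f$. Summation over $k$ completes the proof.
\end{proof}

A sequence $\Gamma$ is \emph{separated} if $|\gamma-\gamma'|\gtrsim\rho(\gamma)$ for distinct points. It is a \emph{net} if it is separated and lies on circles centered at $0$, boundedly many in each $\Omega_k$. Put $\tau_\Gamma=\sum\rho(\gamma)\delta_\gamma$. For a net, $\tau_\Gamma$ satisfies \eqref{C}.

\begin{lemma}\label{sums}
Let $\tau_\Gamma$ satisfy \eqref{C}, and let $W=\sum c_\gamma\Pi_\gamma$ with $c_\gamma\ge0$. Then
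\[
\sum_k\sup_{t\in J_k}\int_0^{2\pi}W(e^{t+i\theta})^p\,d\theta\lesssim\sum c_\gamma^p\rho(\gamma).
\]
If $\Gamma$ is a net and $\tau$ satisfies \eqref{C}, then $\int W^pd\tau$ has the same bound.
\end{lemma}

\begin{proof}
A dyadic decomposition and \eqref{C} give $\int\Pi_\gamma^{\min(p,1)}d\tau\lesssim\rho(\gamma)$, and likewise for the integrals over circles. This settles both claims for $p\le1$. Let $p>1$. For a net we have $\sum\Pi_\gamma\lesssim1$, so that $W^p\lesssim\sum c_\gamma^p\Pi_\gamma$, and the second claim follows. By the dual form of \eqref{poisson} for $\tau_\Gamma$, the terms with $\gamma\in\Omega_j$ have a sum whose $L^p$ norm on any circle in $\Omega_k$ is $\lesssim e^{-\eps|k-j|}(\sum_{\gamma\in\Omega_j}c_\gamma^p\rho(\gamma))^{1/p}$. Young's inequality now yields the first claim.
\end{proof}

\section{Interpolation and sampling in $A^p_\mu$}

By \eqref{local} and Lemmas~\ref{norm} and~\ref{peak}, evaluation at $z$ has norm $\simeq e^{\ph(z)}\rho(z)^{-1/p}$ on $A^p_\mu$. The usual definitions therefore take the following form. Let $\Lambda$ be a sequence of distinct points with no accumulation point in $\D$, and put
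\[
\|a\|_\Lambda^p=\sum_{\lambda\in\Lambda}|a(\lambda)|^pe^{-p\ph(\lambda)}\rho(\lambda).
\]
Then $\Lambda$ is \emph{interpolating} if every $a$ with $\|a\|_\Lambda<\infty$ is the restriction of a function in $A^p_\mu$. It is \emph{sampling} if $\|f\|_\Lambda\simeq\|f\|$ on $A^p_\mu$.

Let $\zeta_\lambda$ be normalized area measure on $D(\lambda)$, and let $L=\sum\zeta_\lambda$. The smoothing serves only to remove logarithmic singularities. Write $G_A\tau(z)=\int g_A(z,w)\,d\tau(w)$, extended by zero outside $A$, and let $n(z)$ be the largest $n$ with $\log|e_n(z)|=\ph(z)$. Our densities are
\[
D^+(\Lambda)=\limsup_{R\to\infty}\frac1R\sup_{z\in\D}G_{B_{n(z)}(R)}L(z),\qquad
D^-(\Lambda)=\liminf_{R\to\infty}\frac1R\inf_{z\in\D}G_{B_{n(z)}(R)}L(z).
\]
Since $G_{B_n(R)}\nu=R-\ph+\log|e_n|$ in $B_n(R)$, the measure $\nu$ itself has density $1$.

Call a real measure $\tau$ \emph{dominated} if $\tau\le\Delta\psi$ for a bounded continuous function $\psi$. In that case $G_A\tau\le2\|\psi\|_\infty$ for every relatively compact disk or annulus $A$.

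\begin{lemma}\label{pot}
Let $\alpha>0$. Let $\tau=L-\alpha\nu$, or let $D^+(\Lambda)<\infty$ and $\tau=\alpha\nu-L$. If for some $R$ we have $G_{B_{n(z)}(R)}\tau(z)<0$ outside a compact set, then $\tau$ is dominated. Consequently,
\begin{align*}
D^+(\Lambda)<\alpha\ &\Longrightarrow\ L-\alpha\nu\text{ is dominated}\ \Longrightarrow\ D^+(\Lambda)\le\alpha,\\
D^-(\Lambda)>\alpha\ &\Longrightarrow\ \alpha\nu-L\text{ is dominated}\ \Longrightarrow\ D^-(\Lambda)\ge\alpha,
\end{align*}
where the second line assumes $D^+(\Lambda)<\infty$.
\end{lemma}

\begin{proof}
The functions $G_{B_n(R)}\tau$ are bounded below uniformly in $n$. In the first case the bound is $-\alpha R$, and in the second case it follows from the first case of the lemma. Let $\tau_0$ be a large multiple of area measure on a large compact disk. Then $\tau_1=\tau-\tau_0$ satisfies the hypothesis at every point, and $G_\D\tau_0$ is bounded. Hence
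\[
\psi=\max_n\big(-G_{B_n(R)}\tau_1\big)
\]
is bounded and strictly positive. Near any point it is the maximum of finitely many functions that are positive there, and each of these has Laplacian $\tau_1$. So $\Delta\psi\ge\tau_1$, and $\Delta(\psi-G_\D\tau_0)\ge\tau$.
\end{proof}

\begin{lemma}\label{finite}
The measure $\tau_\Lambda$ satisfies \eqref{C} if and only if $D^+(\Lambda)<\infty$.
\end{lemma}

\begin{proof}
Assume \eqref{C}, and let $A=B_{n(z)}(1)$. If $D(\lambda)$ meets $A$, then $\lambda\in B_{n(z)}(3)$, and \eqref{dist} and \eqref{green} give $G_A\zeta_\lambda(z)\lesssim\rho(z)\rho(\lambda)(\rho(z)+|z-\lambda|)^{-2}$. Thus $G_AL(z)\lesssim1$ by \eqref{C}, and Lemma~\ref{pot} applies with a large $\alpha$.

Conversely, let $L\le\alpha\nu+\Delta\psi$ with $\psi$ bounded. Let $z\in\Omega_k\subset B_n(2)$, and let $T\ge\rho(z)$ be small. Let $\xi$ be the function $\dist(t,\partial B_n(5))$, extended by zero outside $B_n(5)$ and multiplied by a smooth cutoff at scale $T$ that equals $1$ on $\{|w-z|<2T\}$. The total variation of $\Delta\xi$ is $O(T)$, and $\int\xi\,d\nu\lesssim T$ by \eqref{tent}. Hence $\int\xi\,dL\lesssim T$, which gives \eqref{C} in view of \eqref{dist}.
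\end{proof}

We can now state the main results.

\begin{theorem}\label{main}
Suppose that $p\le1$ or that $\mu$ is engulfing.

{\rm(I)} $\Lambda$ is interpolating for $A^p_\mu$ if and only if it is separated and $D^+(\Lambda)<1$.

{\rm(S)} $\Lambda$ is sampling for $A^p_\mu$ if and only if $D^+(\Lambda)<\infty$ and $\Lambda$ has a separated subsequence $\Lambda'$ with $D^-(\Lambda')>1$.

For arbitrary $p$ and $\mu$, these conditions are sufficient, and they become necessary when $<1$ and $>1$ are replaced by $\le1$ and $\ge1$.
\end{theorem}

\begin{theorem}\label{sharp}
If $p>1$ and $\mu$ is not engulfing, then $A^p_\mu$ has an interpolating sequence with $D^+=1$ and a sampling sequence with $D^-=1$. Thus both {\rm(I)} and {\rm(S)} fail.
\end{theorem}

\begin{corollary}
For every $p$ and $\mu$, no sequence is both interpolating and sampling for $A^p_\mu$. In particular, $A^2_\mu$ has no Riesz basis of normalized reproducing kernels.
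\end{corollary}

It will be seen from \eqref{rhowindow} that $\mu$ is engulfing whenever $\rho$ is comparable to a nonincreasing function. This covers the earlier settings. Suppose that $\widehat\mu(r)=\mu([r,1))$ satisfies $\widehat\mu(r)\lesssim\widehat\mu((1+r)/2)$, as it does in \cite{S93,S13}. Then $p\ph=-\log\widehat\mu+O(1)$ and $\rho\simeq1-|z|$, and for $p=2$ our $R$ corresponds to $m(\log2)/2$ in \cite{S13}. For the weights $e^{-ph}$ of \cite{BDK}, Laplace's method gives $\rho\simeq(\Delta h)^{-1/2}$, which is assumed there to decrease.

On the other hand, let $\mu=\sum_k\exp(-2^k)\delta_{\exp(-2^{-k})}$. Up to a bounded term, $p\ph$ is the polygon with vertices $(-2^{-k},2^k)$. Two consecutive edges have joint deviation $\simeq2^k$, so this $\mu$ is not engulfing.

Sections 4 and 5 prove the two directions of Theorem~\ref{main}, and Section 6 proves Theorem~\ref{sharp}. The corollary is obtained at the end of Section 4.

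\section{Proof of the necessity in Theorem 2}

Let $F_\Lambda$ be an analytic function with simple zeros exactly at $\Lambda$. Put
\[
\sigma_\lambda(z)=\int\log|z-w|\,d\zeta_\lambda(w)-\log|z-\lambda|,\qquad\sigma=\sum\sigma_\lambda,\qquad u=\log|F_\Lambda|+\sigma .
\]
Then $\sigma\ge0$ and $\Delta u=L$. If $\Lambda$ is separated, then $e^{\sigma(z)}\simeq1+\rho(z)/\dist(z,\Lambda)$. By Schwarz's lemma we then have $|f|e^{\sigma-\ph}\lesssim f^*$ whenever $f$ vanishes on $\Lambda$.

We first reduce both parts to separated sequences with $D^+(\Lambda)<\infty$. If $\Lambda$ is sampling, then $D^+(\Lambda)<\infty$ by Theorem~\ref{carleson} and Lemma~\ref{finite}. Choose a separated subsequence $\Lambda'$ such that the disks $\delta D(\lambda')$ cover $\Lambda$. Each $D(\lambda')$ contains boundedly many points of $\Lambda$, so \eqref{cauchy} and Theorem~\ref{carleson} give $\|f\|_\Lambda^p\lesssim\|f\|_{\Lambda'}^p+\delta^p\|f\|^p$. For small $\delta$, the subsequence $\Lambda'$ is sampling, and we replace $\Lambda$ by it.

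If $\Lambda$ is interpolating, the closed graph theorem gives solutions with $\|f\|\lesssim\|a\|_\Lambda$. Let $f_\lambda$ equal $e^{\ph(\lambda)}$ at $\lambda$ and $0$ at the other points, with $\|f_\lambda\|^p\lesssim\rho(\lambda)$. By \eqref{local} and Cauchy's estimate, $\Lambda$ is separated. Suppose that $D(\lambda)$ meets $B_n(1)$, and let $A=B_n(7)$, so that $d(\lambda)\simeq\rho(\lambda)$. The function $v=\log|f_\lambda/e_n|+\sigma-\sigma_\lambda$ satisfies $\Delta v\ge L-\zeta_\lambda$ and $v(\lambda)\ge0$, and $e^v\lesssim f_\lambda^*$ on $\partial A$. By Jensen's inequality, \eqref{local}, and \eqref{green},
\[
G_A(L-\zeta_\lambda)(\lambda)\le\int v\,d\omega_\lambda\le\frac1p\log\int e^{pv}d\omega_\lambda\le C.
\]
In $2D(\lambda)$, the function $G_AL$ is a positive harmonic function plus a bounded one, so $G_AL\lesssim1$ on $D(\lambda)$. The maximum principle now gives $G_{B_n(1)}L\lesssim1$ everywhere, and $D^+(\Lambda)<\infty$ by Lemma~\ref{pot}.

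From here on the two cases run in parallel. Let $J=[a,b]\subset[-1,0)$, and let $H$ be harmonic in the annulus $J$ and continuous up to its boundary. Put
\[
V=\ph-u+H\quad\text{in case (I)},\qquad V=u-\ph+H\quad\text{in case (S)}.
\]
In case (S), let $q=p$. In case (I), let $q=p/(p-1)$ if $p>1$ and $q=\infty$ otherwise. Let $I(t)$ be the norm of $e^{V(e^{t+i\theta})}$ in $L^q(d\theta/2\pi)$.

\begin{lemma}\label{three}
The following statements hold with constants independent of $J$ and $H$.

{\rm(a)} $\max_JI\le C_0(I(a)+I(b))$.

{\rm(b)} Given $\delta>0$, there is an $m$ such that $I(t_k)\le\delta\max_JI$ for all but at most $m$ of the points $t_k\in J$.

{\rm(c)} If $p\le1$ and $\delta>0$, there is a $K$ such that $I(t)\le\delta\max_JI$ whenever $t\in J$ and $\dist(t,\partial J)\ge K\rho(t)$.
\end{lemma}

\begin{proof}
We may assume that $H$ is harmonic across the boundary. After adding a multiple of $t$ bounded by $1$, we may also assume that $e^H=|h|$ with $h$ analytic. Since $L-\alpha\nu$ is dominated for some $\alpha$, the potential $G_A(L+\nu)$ is bounded for annuli $A$ of deviation at most $1$. On such annuli $V$ is harmonic, and hence $\log I$ is convex, up to a bounded term.

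Call $[a,a+\rho(a)/2]$ and $[b-\rho(b)/2,b]$ the \emph{margins}, and let $\widehat I$ be the maximum of $I$ over them. They meet boundedly many cells. Call the other points of $J$ \emph{inner}; they satisfy $\dist(t,\partial J)\ge\rho(t)/3$. If $b-a\le\max(\rho(a),\rho(b))$, then (a) and (b) are immediate. Otherwise convexity gives $\widehat I^{\,2}\lesssim(I(a)+I(b))\max_JI$. So (a) and (b) will both follow if we prove
\begin{equation}\label{sum}
\sum_iI(s_i)^q\lesssim\widehat I^{\,q}
\end{equation}
for inner points $s_i$ in distinct cells. We do this for $q<\infty$ and argue directly for $q=\infty$.

\emph{Case} (S). The function $F=hF_\Lambda$ satisfies $|F|e^{-\ph}\le e^V\lesssim F^*$. Let $\Phi$ be a Lipschitz function, supported in the annulus $J$ and vanishing on $\Lambda$, with $|\bar\partial\Phi|e^{-\ph}\le\sum c_\gamma\rho(\gamma)^{-1}1_{D(\gamma)}$ for a net $\Gamma$. We claim that
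\begin{equation}\label{apriori}
\sum_k\max_{J_k}m_\Phi\lesssim\sum c_\gamma^p\rho(\gamma).
\end{equation}
Indeed, the function
\[
g(z)=\frac1\pi\int\frac{P_w(z)}{z-w}\,\bar\partial\Phi(w)\,dA(w)
\]
satisfies $\bar\partial g=\bar\partial\Phi$ and $|g|e^{-\ph}\lesssim\sum c_\gamma\Pi_\gamma$. Hence $\Phi-g\in A^p_\mu$ and $\|\Phi-g\|\lesssim\|g\|_\Lambda$, and \eqref{apriori} follows from Lemmas~\ref{norm} and~\ref{sums}.

Let $\eta$ be a radial cutoff that rises from $0$ to $1$ on $[a+\rho(a)/8,a+\rho(a)/4]$ and returns to $0$ in the same way near $b$. Apply \eqref{apriori} to $\Phi=\eta F$, with $c_\gamma\simeq F^*(\gamma)$. By \eqref{local}, the right side is $\lesssim\widehat I^{\,p}$ and the left side is $\gtrsim\sum I(s_i)^p$. This proves \eqref{sum}.

For (c), write $\rho=\rho(t)$. We may assume that $J=[t-K\rho,t+K\rho]$ and $\max_JI=1$. Let $K_0$ be large and $K$ much larger. Put $w_j=e^{t+i(\theta_0+jK_0\rho)}$ for $1\le j\le N$, and
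\[
\Phi(z)=\eta(z)F(z)\,\rho\,(K_0\rho)^{N-1}\prod_{j=1}^N\frac{1-\eta_j(z)}{z-w_j},
\]
where $\eta_j$ is a cutoff supported in $D(w_j)$ and equal to $1$ on $\frac12D(w_j)$. The factor multiplying $\eta F$ is $O(1)$ on $D(w_j)$. It has modulus $\simeq\rho/|z-w_j|$ for $\rho<|z-w_j|<K_0\rho/10$, and it is $\lesssim\rho(K_0\rho)^{N-1}(K\rho+|z-w_1|)^{-N}$ on the margins. We average \eqref{apriori} over $\theta_0$. Since $p\le1$, we get
\[
\rho\log K_0\max_{|s-t|\le\rho/16}m_F(s)\lesssim\rho+\rho K_0^{(N-1)p}K^{1-Np}.
\]
The maximum is $\gtrsim I(t)^p$ by \eqref{local}. Choosing first $K_0$ and then $K$, we obtain (c).

\emph{Case} (I). The meromorphic function $F=h/F_\Lambda$ satisfies $e^V=|F|e^{\ph-\sigma}$. Choose a net $\Gamma$ on the circles $t=s_i$ such that the disks $\frac14D(\gamma)$ cover these circles. Some circle about $\gamma$ in $D(\gamma)\setminus\frac14D(\gamma)$ has distance $\gtrsim\rho(\gamma)$ from $\Lambda$. By the maximum principle, it contains a point $z_\gamma$ with
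\[
\sup_{\frac14D(\gamma)}e^V\lesssim e^{V(z_\gamma)}\simeq|F(z_\gamma)|e^{\ph(z_\gamma)} .
\]
Given numbers $c_\gamma$, Lemma~\ref{sums} and the interpolation property provide an $f$ with $\|f\|^p\lesssim\sum|c_\gamma|^p\rho(\gamma)$ such that
\[
g(z)=\sum_\gamma c_\gamma\rho(\gamma)e^{\ph(z_\gamma)}\frac{P_{z_\gamma}(z)}{z-z_\gamma}-f(z)
\]
vanishes on $\Lambda$. Then $\Theta=gF$ has poles only at the points $z_\gamma$. Moreover $|\Theta|=Ye^V$, where, by Schwarz's lemma near $\Lambda$,
\begin{equation}\label{Y}
Y(z)=|g(z)|e^{\sigma(z)-\ph(z)}\lesssim f^*(z)+\sum|c_\gamma|\Pi_\gamma(z)\Big(1+\frac{\rho(\gamma)}{|z-z_\gamma|}\Big).
\end{equation}
Let $y(s)=\int Y(e^{s+i\theta})^pd\theta$, and call $s$ \emph{regular} if $|s-s_i|\ge\rho(s_i)/4$ for all $i$. In particular, $a$ and $b$ are regular. By \eqref{local} and Lemmas~\ref{norm} and~\ref{sums},
\begin{equation}\label{y}
\sum_k\sup\{y(s):s\in J_k\text{ regular}\}\lesssim\sum|c_\gamma|^p\rho(\gamma).
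\end{equation}
If $p>1$, the residue theorem and H\"older's inequality give
\[
\Big|\sum c_\gamma\rho(\gamma)e^{\ph(z_\gamma)}F(z_\gamma)\Big|\lesssim\Big(\sum|c_\gamma|^p\rho(\gamma)\Big)^{1/p}(I(a)+I(b)),
\]
and \eqref{sum} follows by duality.

Now let $p\le1$, let $t$ be inner, and write $\rho=\rho(t)$. We use a single point $z_\gamma$, with $e^{V(z_\gamma)}\gtrsim I(t)$ and $c_\gamma=1$. Let $a'<t<b'$ be regular points of $J$, let $A$ be the annulus $(a',b')$, and put $d=d(z_\gamma)\gtrsim\rho$. The function $|\Theta|^pe^{-pg_A(z_\gamma,\cdot)}$ is subharmonic in $A$. By \eqref{green},
\[
(\rho I(t)/d)^p\lesssim d^{-1}\big(y(a')I(a')^p+y(b')I(b')^p\big).
\]
Since $p\le1$, it follows that $I(t)^p\lesssim\rho^{-1}(y(a')I(a')^p+y(b')I(b')^p)$. Taking $a'=a$ and $b'=b$, we get (a). If $J$ contains $m$ cells on each side of $t$, with $m$ large, then \eqref{y} lets us choose $a'$ and $b'$ with $y(a')+y(b')\lesssim\rho/m$. This gives (b).

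For (c), assume that $\max_JI=1$ and $I(t)>\delta$. The function $\Psi=(z-z_\gamma)\Theta/\rho$ is analytic in a disk $E$ with center $z_\gamma$ and radius $\simeq K\rho$. There $|\Psi|\lesssim K(f^*+\Pi_\gamma)$ by \eqref{Y}, so the mean of $|\Psi|^p$ over $E$ is $\lesssim K^{p-1}\le1$. Hence $|\Psi|\lesssim1$ on $\frac12E$. Since $|\Psi(z_\gamma)|\gtrsim\delta$, we have $|\Psi|\gtrsim\delta$ on a concentric disk of radius $c\delta K\rho$. Integrating $|\Theta|^p$ over the circle $s=t+\rho$, we get $y(t+\rho)\gtrsim\delta^p\rho\log(c\delta K)$. This contradicts \eqref{y} when $K$ is large.
\end{proof}

We next show that part (a) survives a small change of the weight. Let $I_\eps=Ie^{-\eps\ph}$, and consider the inequality
\begin{equation}\label{stable}
\max_JI_\eps\lesssim I_\eps(a)+I_\eps(b)\qquad\text{for all $J$ and $H$}.
\end{equation}
It always holds for $\eps=0$. We claim that it holds for some $\eps>0$ if $p\le1$ or $\mu$ is engulfing.

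Let $\delta=1/(6C_0)$. There is an $R_0$ such that
\begin{equation}\label{drop}
\kappa(J)\ge R_0\quad\Longrightarrow\quad\min_JI\le\frac\delta3\max_JI .
\end{equation}
Indeed, if the conclusion fails, then by (b) the interval $J$ meets at most $m+1$ cells. If $\mu$ is engulfing, induction on $m$ shows that $J$ lies in some $B_n(R')$ with $R'$ depending only on $m$, so that $\kappa(J)\le R'$. If $p\le1$, then (c) shows that $\dist(t,\partial J)<K\rho(t)$ throughout $J$, so that $\kappa(J)\lesssim K(m+1)$ by \eqref{tent} and \eqref{mass}.

Set $\eps=1/R_0$. On an interval of deviation at most $R_0$, we may absorb the chord of $\eps\ph$ into $H$. There $I_\eps$ thus lies between $\widetilde I$ and $e\widetilde I$, for a function $\widetilde I$ to which Lemma~\ref{three} and \eqref{drop} apply. Suppose that $\max_JI_\eps=1$ while $I_\eps(a),I_\eps(b)<\delta$. Let $J'$ be a component of $\{I_\eps\ge\delta\}$ on which the maximum is attained. If $\kappa(J')\le R_0$, then (a) gives $1\le2eC_0\delta$, which is false. Otherwise $J'$ has a subinterval of deviation $R_0$, and \eqref{drop} gives $\delta\le e\delta/3$, which is also false. This proves the claim.

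It remains to pass from \eqref{stable} to the densities. Put $\tau=L-(1-\eps)\nu$ in case (I) and $\tau=(1+\eps)\nu-L$ in case (S). Let $R$ be large, let $z$ be so close to the unit circle that $A=B_{n(z)}(R)$ lies in $\{|w|>1/2\}$, and put $d=d(z)\lesssim R\rho(z)$. Let $z'$ be the reflection of $z$ in the nearest point of $\partial A$. With $J=\overline A$, we can choose $H$ so that
\[
V(w)-\eps\ph(w)=G_A\tau(w)+N\log\frac d{|w-z'|}.
\]
Then $I_\eps(a)+I_\eps(b)\lesssim d^{1/q}$. On $D(z)$, the left side is harmonic up to a bounded term. The sub-mean value property and \eqref{stable} therefore give
\[
e^{G_A\tau(z)}\lesssim\rho(z)^{-1/q}\max_JI_\eps\lesssim R^{1/q}.
\]
For any $\eps'>0$, we thus have $G_A(\tau-\eps'\nu)(z)<0$ if $R$ is large enough. By Lemma~\ref{pot}, $D^+(\Lambda)\le1-\eps$ in case (I) and $D^-(\Lambda)\ge1+\eps$ in case (S). All the necessity statements of Theorem~\ref{main} are proved.

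\begin{proof}[Proof of the corollary]
Suppose that $\Lambda$ is both interpolating and sampling, and let $A$ be an annulus consisting of many cells. The function $V=G_A(L-\nu)$ is admissible in case (I), and $-V$ is admissible in case (S). Both vanish on $\partial A$. By parts (a) and (b) of Lemma~\ref{three}, there is a circle on which the relevant norms of $e^V$ and $e^{-V}$ are both less than $1$. By Jensen's inequality, the mean of $V$ over this circle is both negative and positive, which is absurd.
\end{proof}

\section{Proof of the sufficiency in Theorem 2}

Both parts depend on a barrier that plays the role of $1-|z|^2$ in the standard case.

\begin{lemma}\label{barrier}
For $0<\eps\le1$, there is a continuous radial function $\chi\simeq\rho$ with $\Delta\chi\le\eps\chi\nu$.
\end{lemma}

\begin{proof}
For $t\ge-1$, let $\ell_t$ be the line with slope $(x_-+x_+)/2$ and $\ell_t(t)=\ph(t)-1$. Since $x_\pm$ are $1$-slopes at $t$, we have $\ph(s)-\ell_t(s)\ge|s-t|/(2\rho(t))$. The function
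\[
\chi_t=\rho(t)\big(1+\eps(\ph-\ell_t)\big)
\]
therefore satisfies $\chi_t(s)\ge\rho(t)+\eps|s-t|/2\ge\eps\rho(s)/2$. Also $\chi_t(t)\le2\rho(t)$ and $\chi_t''\le\eps\chi_t\ph''$. The last inequality holds for the constant $1$ as well, and it is preserved by minima and decreasing limits. Take $\chi=\min(1,\inf_t\chi_t)$. This function equals $1$ near the origin, and it is continuous because $\chi-\eps\ph$ is concave in $\log|z|$.
\end{proof}

\begin{proof}[Proof of the sufficiency in part {\rm(I)}]
Choose $\eps>0$ with $(1+\eps)D^+(\Lambda)<1-2\eps$, and put $\alpha=1-\eps$. By Lemma~\ref{pot}, there is a bounded continuous $\psi$ such that $w=\alpha\ph-u+\psi$ satisfies
\[
\Delta w\ge\eps(\nu+L).
\]
We first construct analytic functions $f_\lambda$ vanishing on $\Lambda\setminus\{\lambda\}$ and satisfying
\begin{equation}\label{bio}
f_\lambda(\lambda)=e^{\alpha\ph(\lambda)},\qquad|f_\lambda|\lesssim e^{\alpha\ph}.
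\end{equation}
Let $E$ be analytic in $D(\lambda)$, with $E(\lambda)=e^{\alpha\ph(\lambda)}$ and $|E|\simeq e^{\alpha\ph}$. Let $\eta$ be a smooth cutoff supported in $\delta D(\lambda)$ and equal to $1$ on $\frac\delta2D(\lambda)$, where $\delta$ is small compared with the separation constant. Put $v=E\bar\partial\eta/F_\Lambda$, and let $\chi$ be given by Lemma~\ref{barrier} with $\eps/2$ in place of $\eps$. Viewing $L$ as a function, we have $|v|e^{-w}\lesssim\rho^{-1}1_{\delta D(\lambda)}\lesssim\chi L$.

Fix a large disk $\Omega\Subset\D$, and replace $w$, $\nu$, $L$, and $\chi$ by their convolutions with a sufficiently narrow bump function. The above inequalities persist on $\Omega$, and $\Delta\chi\le\eps\chi\nu$. Let $\nabla_w$ be the unitary connection with components $\partial-\partial w$ and $\bar\partial+\bar\partial w$. Then
\[
4(\bar\partial+\bar\partial w)(\partial-\partial w)=\nabla_w^2-2\pi\Delta w .
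\]
Since $\Delta w\ge0$, we can solve $(\bar\partial+\bar\partial w)(\partial-\partial w)\beta=ve^{-w}$ in $\Omega$ with $\beta=0$ on $\partial\Omega$. Kato's inequality gives
\[
\Delta|\beta|\ge|\beta|\Delta w-\tfrac2\pi|v|e^{-w}\ge\eps(\nu+L)|\beta|-C\chi L .
\]
Hence $Z=|\beta|-C\chi/\eps$ satisfies $\Delta Z\ge\eps(\nu+L)Z$. It is negative on $\partial\Omega$, so $Z\le0$, and $|\beta|\lesssim\rho$.

The function $U=e^{2w}\partial(e^{-w}\beta)$ solves $\bar\partial U=v$. Let $D(z)\subset\Omega$, and let $\xi$ be a cutoff supported in $D(z)$ and equal to $1$ on $\frac12D(z)$. Integration by parts gives
\[
X:=\int\xi^2|U|^2e^{-2w}dA=-\int\overline{\bar\partial(\xi^2U)}\,e^{-w}\beta\,dA\lesssim\rho(z)X^{1/2}+\rho(z)^2,
\]
so that $X\lesssim\rho(z)^2$. We have $|F_\Lambda|\le e^u\simeq e^{\alpha\ph-w}$. By the sub-mean value property, the analytic function $\eta E-F_\Lambda U$ is therefore $O(e^{\alpha\ph(z)})$ at $z$, uniformly in $\lambda$ and $\Omega$. Letting $\Omega\uparrow\D$ and using normal families, we obtain \eqref{bio}.

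Now take the peak functions of Lemma~\ref{peak} for this $\eps$, and set
\[
f=\sum_\lambda a(\lambda)e^{-\alpha\ph(\lambda)}f_\lambda P_\lambda .
\]
Then $f=a$ on $\Lambda$ and $|f|e^{-\ph}\lesssim\sum|a(\lambda)|e^{-\ph(\lambda)}\Pi_\lambda$. By Lemmas~\ref{norm}, \ref{sums}, and~\ref{finite}, the series converges in $A^p_\mu$, and $\|f\|\lesssim\|a\|_\Lambda$.
\end{proof}

\begin{proof}[Proof of the sufficiency in part {\rm(S)}]
Theorem~\ref{carleson} and Lemma~\ref{finite} give $\|f\|_\Lambda\lesssim\|f\|$. For the opposite inequality we may assume that $\Lambda=\Lambda'$. Choose $\alpha<1$ and $0<\eps<1/p$ with $\alpha D^-(\Lambda)>1+\eps$. By Lemma~\ref{pot}, there is a bounded continuous $\psi$ with $\Delta\psi\ge(1+\eps)\nu-\alpha L$.

For small $\delta$, define $L^\delta$ and $\sigma^\delta$ like $L$ and $\sigma$, but with the disks $\delta D(\lambda)$. The function $\sigma-\sigma^\delta$ is continuous, it has Laplacian $L-L^\delta$, and $0\le\sigma-\sigma^\delta\le\log(1/\delta)+C$. Given $f\in A^p_\mu$, put
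\[
U=|f|^p\exp p\big(\psi-\ph+\alpha(\sigma-\sigma^\delta)\big).
\]
From $\Delta U\ge U\Delta\log U$ we get $\Delta U\ge p\eps U\nu-pUL^\delta$. Let $\overline U$ and $S$ be the rotation averages of $U$ and $pUL^\delta$. By Lemma~\ref{norm}, $\overline U$ tends to $0$ at the unit circle. So for $c>0$, the function $U_c=(\overline U-c)_+$ has compact support, and it satisfies $\Delta U_c\ge p\eps U_c\nu-S$.

Integrate this inequality against the function $\chi$ of Lemma~\ref{barrier} with $\Delta\chi\le\frac12p\eps\chi\nu$, and let $c\to0$. We obtain $\int\rho U\,d\nu\lesssim\int\rho U\,dL^\delta$, with a constant independent of $\delta$. By Lemma~\ref{norm}, \eqref{cauchy}, and Theorem~\ref{carleson},
\[
\|f\|^p\lesssim\delta^{-p\alpha}\sum_\lambda\rho(\lambda)\sup_{\delta D(\lambda)}|f|^pe^{-p\ph}
\lesssim\delta^{-p\alpha}\|f\|_\Lambda^p+\delta^{p(1-\alpha)}\|f\|^p .
\]
The last term is absorbed when $\delta$ is small.
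\end{proof}

\section{Proof of Theorem 3}

Suppose that $\mu$ is not engulfing. Then there are a number $R$ and pairs $n_j<n_j'$, tending to infinity, such that $B_{n_j}(R)$ and $B_{n_j'}(R)$ intersect and the deviation of their union tends to infinity. On this union, $\ph$ is within $R$ of the larger of the two lines $\log|e_{n_j}|$ and $\log|e_{n_j'}|$. Let $s_j$ be the point where these lines cross, and put $N_j=n_j'-n_j$. It follows that there are numbers $K_j\to\infty$ such that
\begin{equation}\label{window}
\ph=\max(\log|e_{n_j}|,\log|e_{n_j'}|)+O(1),\qquad|t-s_j|\le K_j/N_j .
\end{equation}
On the interval $W_j=(s_j^-,s_j^+)$, where $s_j^\pm=s_j\pm K_j/(2N_j)$, we consequently have
\begin{equation}\label{rhowindow}
\rho(t)\simeq1/N_j+|t-s_j| .
\end{equation}
Passing to a subsequence, we may assume that the intervals in \eqref{window} are separated from each other by at least $m$ cells, where $m$ is large. Let $\Lambda_j=\{z:z^{N_j}=e^{N_js_j}\}$. The Marcinkiewicz--Zygmund inequality \cite[Ch.~X]{Z} says that, for $1<p<\infty$ and polynomials $Q$ of degree less than $M$, the quantity $M_p(1,Q)^p$ is comparable to the mean of $|Q|^p$ over the $M$th roots of unity. Thus
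\begin{equation}\label{MZ}
m_g(s_j)\simeq\|g\|_{\Lambda_j}^p\qquad\text{for }g\in\operatorname{span}\{z^n:n_j\le n<n_j'\}.
\end{equation}

Let $\Lambda=\bigcup\Lambda_j$. Given $a$, let $f_j$ be the polynomial in this span that equals $a$ on $\Lambda_j$. By the maximum principle,
\[
M_p(e^t,f_j)\le M_p(e^{s_j},f_j)\max\big(e^{n_j(t-s_j)},e^{n_j'(t-s_j)}\big).
\]
Both $n_j$ and $n_j'$ are $O(1)$-slopes at $s_j$, so \eqref{decay} and \eqref{MZ} give
\[
m_{f_j}(t)^{1/p}\lesssim e^{-|k(t)-k(s_j)|}\|a\|_{\Lambda_j}.
\]
By Lemma~\ref{norm} and \eqref{local}, the sum $f=\sum f_j$ satisfies $\|f\|\lesssim\|a\|_\Lambda$ and $\|f-a\|_\Lambda\lesssim e^{-m}\|a\|_\Lambda$. If $m$ is large, iteration shows that $\Lambda$ is interpolating.

To get a sampling sequence, let $\mathcal T$ consist of the points $s_j^\pm$ and of those $t_k$ that lie in no $W_j$. On each circle $t\in\mathcal T$, place equidistant points with spacing $\simeq\delta\rho(t)$, and let $\widetilde\Lambda$ be the union of these points and $\Lambda$. The measure $\tau_{\widetilde\Lambda}$ satisfies \eqref{C}. By \eqref{local} and \eqref{cauchy},
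\[
\sum_{t\in\mathcal T}m_f(t)\lesssim\|f\|_{\widetilde\Lambda}^p+\delta^p\|f\|^p,
\]
with a constant independent of $\delta$. Each $W_j$ contains boundedly many $t_k$, and on $W_j$ we have $m_f\lesssim m_f(s_j^-)+m_f(s_j)+m_f(s_j^+)$ by \eqref{window} and convexity. In view of Lemma~\ref{norm}, $\widetilde\Lambda$ will therefore be sampling for small $\delta$ once we show that
\begin{equation}\label{last}
m_f(s_j)\lesssim\|f\|_{\Lambda_j}^p+m_f(s_j^-)+m_f(s_j^+).
\end{equation}
Write $f=f_-+g+f_+$, splitting the Taylor series at $n_j$ and $n_j'$. By M.~Riesz's theorem, the maximum principle, and \eqref{window}, we have $m_{f_\pm}(t)\lesssim m_f(s_j^\pm)$ for $t\in W_j$. By \eqref{local}, the same bounds hold for $\|f_\pm\|_{\Lambda_j}^p$. Applying \eqref{MZ} to $g$, we get \eqref{last}.

Finally, let $A=\{|t-s_j|<K/N_j\}$ with $1\le K\le K_j/4$. For either of the two sequences, the means of $G_AL$ and $G_A\nu$ over the circle $t=s_j$ are both $K/2+O(1)$. Since $K$ can be arbitrarily large, $L-\alpha\nu$ is not dominated when $\alpha<1$, and $\alpha\nu-L$ is not dominated when $\alpha>1$. Lemma~\ref{pot} gives $D^+(\Lambda)\ge1$ and $D^-(\widetilde\Lambda)\le1$. The opposite inequalities hold by Theorem~\ref{main}. \qed

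\end{document}
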